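# Gaudin eigenspaces and Mirković–Vilonen cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the coefficients on the Mirković–Vilonen basis in type $A$ with dimensions of generalized eigenspaces of Gaudin operators. We deduce that this basis contains all cluster monomials, as expected since the work of Anderson and Kogan. We also determine the Calogero–Moser cellular characters of $G(l,1,n)$ at integral charges, and we disprove Lacabanne's conjecture that they are the constructible characters of Leclerc and Miyachi.

&nbsp;

Let $N$ be the group of upper unitriangular complex matrices of size $m$. The ring $\mathbb C[N]$ is a cluster algebra [BFZ, GLS] and has three distinguished bases. Two of them are known to contain all cluster monomials: the dual semicanonical basis [GLS] and the dual canonical basis [KKKO, Qin]. The third one, $(b_Z)$, comes from the Mirković–Vilonen (MV) cycles $Z$ of the affine Grassmannian.

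The conjecture that it also contains the cluster monomials goes back to Anderson and Kogan [AK]; see [BKK, Kam] for other types. To our knowledge, it has been established only in small rank (see [BDK]) and for certain seeds attached to reduced words [BGL]. Our first result settles it for every $m$.

***Theorem A.*** — *Every cluster monomial of $\mathbb C[N]$ belongs to the MV basis.*

We prove this by showing that certain coefficients are dimensions. Let $M$ be a finite dimensional module over the degenerate affine Hecke algebra $\mathbb H_n$, with contents in $\{1,\dots,m-1\}$. It has a class $[M]\in\mathbb C[N]$. It also splits into generalized eigenspaces $M^{u,\xi}$ under $n$ commuting Gaudin operators, which depend on a point $u\in(\mathbb C^\times)^n$.

***Theorem B.*** — *For general $u$, there are pairwise disjoint non-empty finite subsets $\Sigma_Z\subset\mathbb C^n$, indexed by the classes of $n$-dimensional MV cycles, with the following property. For every $M$ as above, $\dim M^{u,\xi}$ is the coefficient of $b_Z$ in $[M]$ if $\xi\in\Sigma_Z$, and is $0$ if $\xi$ lies in no $\Sigma_Z$.*

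*In particular, the elements of the dual canonical basis have non-negative integer coefficients on the MV basis.*

The method comes from Bonnafé's work on regular automorphisms [Bon]. He studies components of subvarieties of a Calogero–Moser space by reading the fibers of Verma modules as generalized eigenspaces of Gaudin operators, and then lets an element of the normalizer permute these eigenspaces. The first step leads to Theorem B. The second leads to part (b) below.

Let $r\in\mathbb Z^l$. It defines a parameter for the reflection group $G(l,1,n)$, and it attaches to each $l$-partition $\lambda$ of $n$ a product of flag minors $\Delta_\lambda\in\mathbb C[N]$, for $m$ large (see §5.C).

***Theorem C.*** — (a) *The Calogero–Moser cellular characters of $G(l,1,n)$ are the non-zero sums $\sum_\lambda[\Delta_\lambda:b_Z]\,\chi_\lambda$.*

(b) *If $n=16$ and four entries of $r$ are $k,k,k+2,k+2$ for some $k$, then the set of these characters differs from the set of constructible characters of Leclerc and Miyachi.*

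Equality of these two sets was conjectured by Lacabanne [La], and studied further in [JL1, JL2]. It therefore fails for every $l\ge4$.

Several ingredients have older sources. The passage from Gaudin eigenvalues to differential operators is a form of the correspondence of Mukhin, Tarasov and Varchenko [MTV]. We obtain the version we need from a computation in the manner of Wilson [Wi] and from the Matsuo–Cherednik map [Ma, Ch]. Evidence for the positivity in Theorem B, based on characteristic cycles, was given by Leroux-Lapierre [LL]. That the MV basis differs from the dual canonical basis was shown in [BKK]. We do not use this fact, and Theorem C gives another proof of it.

**General notation.** If $b$ belongs to a basis of $\mathbb C[N]$, then $[f:b]$ is the coefficient of $b$ in $f$. "General" means "in a dense Zariski open subset". The column vector with all entries $1$ is written $\mathbf 1$.

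## 1. Set-up

> **Hypothesis and notation.** *The matrix entries on $N$ are written $x_{ij}$, so that $x_{ii}=1$. The standard basis of $\mathbb Z^m$ is $(\varepsilon_j)$. A weight is an element $\nu=\sum_i\nu_i(\varepsilon_i-\varepsilon_{i+1})$ with $\nu_i\in\mathbb N$, and its height is $\sum_i\nu_i$. We give $x_{ij}$ the weight $\varepsilon_i-\varepsilon_j$.*

### 1.A. MV cycles

A *lattice* is a free $\mathbb C[z]$-submodule of rank $m$ of $\mathbb C(z)^m$. The lattices which agree with $L_0=\mathbb C[z]^m$ away from $z=0$ form the affine Grassmannian $\mathcal G$.

For $L\in\mathcal G$, consider the vectors of $L$ whose first $j-1$ coordinates vanish. Their $j$-th coordinates form a module $z^{-\mu_j}\mathbb C[z]$, and this defines $\mu(L)\in\mathbb Z^m$. Using instead the vectors whose last $m-j$ coordinates vanish, we get $\mu'(L)\in\mathbb Z^m$. The lattice $\operatorname{diag}(t,t^2,\dots,t^m)L$ tends to $z^{-\mu(L)}L_0$ as $t\to0$, and to $z^{-\mu'(L)}L_0$ as $t\to\infty$.

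An *MV cycle* of origin $\mu$ and weight $\nu$ is the closure of an irreducible component of
$$\{L\in\mathcal G\mid \mu(L)=\mu,\ \mu'(L)=\mu-\nu\}.$$
It is a projective variety whose dimension is the height of $\nu$. The diagonal matrices $z^\kappa$, for $\kappa\in\mathbb Z^m$, permute the MV cycles. Each orbit, or *class*, has exactly one member of given origin. The MV basis $(b_Z)$ is indexed by these classes, and $b_Z$ has the weight of $Z$. (Our lattices are dual to those of [BKK].)

Let $Z_1,\dots,Z_k$ be MV cycles and let $h_1,\dots,h_k\in\mathbb C$ be distinct. We write $Z_1(h_1)\times\dots\times Z_k(h_k)$ for the variety of lattices which agree near $h_a$ with a point of $Z_a$, in the coordinate $z-h_a$, and with $L_0$ elsewhere.

Let $e_1,\dots,e_{m-1}$ be the Chevalley generators of the Lie algebra of $N$. They act on $\mathbb C[N]$ as left-invariant vector fields. We use the following results of [BKK].

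**Theorem 1.1.** (a) *Let $J\subset\{1,\dots,m\}$ have $k$ elements. The closure $Z_J$ of*
$$\{L\mid L_0\subset L\subset z^{-1}L_0,\ \mu'(L)=\textstyle\sum_{j\in J}\varepsilon_j\}$$
*is an MV cycle, and $b_{Z_J}$ is the minor with rows $1,\dots,k$ and columns $J$.*

(b) *Let $\sum c_Z[Z]$ be the limit of the cycle $Z'(0)\times Z''(h)$ as $h\to0$. Then the $Z$ are MV cycles whose origin is the sum of the origins of $Z'$ and $Z''$, and $b_{Z'}b_{Z''}=\sum c_Zb_Z$.*

(c) *The MV basis contains $1$. If $b$ belongs to it and $k$ is maximal with $e_i^kb\neq0$, then $e_i^kb/k!$ belongs to it. The dual canonical basis has the same property.*

Part (b) is [BKK, Theo. 7.11]; in [AK] it is the definition of the product. It is stated for the origin $0$. The general case follows by applying $z^{\kappa'}(z-h)^{\kappa''}$, since MV cycles are stable under invertible diagonal matrices over $\mathbb C[[z]]$. By (b), the structure constants of the MV basis lie in $\mathbb N$.

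Let $\mathbb P_{i,d}\simeq\mathbb P^d$ be the set of lattices $L_0+\mathbb Cz^{-1}p$ with $0\ne p\in\langle\varepsilon_i,\dots,\varepsilon_{i+d}\rangle$. It has origin $\varepsilon_i$ and lies in the class of $Z_{\{1,\dots,i-1,i+d\}}$. Its basis element is therefore $x_{i,i+d}$.

### 1.B. Degenerate affine Hecke algebra

The algebra $\mathbb H_n$ is generated by $\mathfrak S_n$ and by commuting elements $X_1,\dots,X_n$. The remaining relations say that the elements
$$\bar X_i=X_i-\sum_{j<i}(i\,j)$$
satisfy $w\bar X_iw^{-1}=\bar X_{w(i)}$ for $w\in\mathfrak S_n$. Modules are finite dimensional, and their *contents* are the eigenvalues of the $X_i$. Parabolic induction is written $\times$.

For $\theta\in\mathbb C$ and $d\ge0$, let $S(\theta,d)$ be the one-dimensional $\mathbb H_d$-module on which $\mathfrak S_d$ acts trivially and $X_k$ acts by $\theta+k-1$. Let $R$ be the Grothendieck ring of the modules over all the $\mathbb H_n$ with contents in $\{1,\dots,m-1\}$.

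The next theorem is classical [Ze, Ar]; see [LNT, BK] for this formulation. We view $\mathbb C[N]$ as the graded dual of the enveloping algebra.

**Theorem 1.2.** (a) *There is a ring isomorphism $R\to\mathbb Z[x_{ij}]$, $M\mapsto[M]$, such that $[M](e_{i_1}\cdots e_{i_n})$ is the multiplicity of $(i_1,\dots,i_n)$ as a joint eigenvalue of $(X_1,\dots,X_n)$. In particular, $[S(i,d)]=x_{i,i+d}$.*

(b) *The classes of the simple modules form the dual canonical basis.*

(c) *If $\theta_1,\dots,\theta_l\in\mathbb C$ are distinct modulo $\mathbb Z$, then $S(\theta_1,d_1)\times\dots\times S(\theta_l,d_l)$ is simple. The joint eigenvalues of $(X_1,\dots,X_n)$ on it are the shuffles of the sequences $(\theta_a,\dots,\theta_a+d_a-1)$, each with multiplicity one.*

### 1.C. Gaudin operators

Let $\mathcal U\subset(\mathbb C^\times)^n$ be the set of points with distinct coordinates. For $u\in\mathcal U$, the elements
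$$G_i(u)=\bar X_i+\sum_{j\ne i}\frac{u_i}{u_i-u_j}\,(i\,j)\qquad(1\le i\le n)$$
of $\mathbb H_n$ commute [Ch]. Their sum is $X_1+\dots+X_n$. Moreover, $G_i(u)$ tends to $X_i$ when all the ratios $u_j/u_{j+1}$ tend to $0$.

For $\xi\in\mathbb C^n$, let $M^{u,\xi}$ be their joint generalized eigenspace in a module $M$. We define a zero-cycle on $\mathbb C^n$ by
$$\operatorname{Sp}_u(M)=\sum_\xi\dim(M^{u,\xi})\,[\xi].$$
It is additive on short exact sequences.

## 2. Wronskians

In this section and the next one, $s$ is a complex variable, $t=e^s$ and $\partial=d/ds$. Differential operators are written with their coefficients on the left.

### 2.A. Apparent singularities

**Lemma 2.1.** *Let $\mathcal D$ be a monic differential operator of order $l$ near $s_0$, of the form*
$$\mathcal D=(s-s_0)^{-1}\rho(\partial)+\sigma(\partial)+O(s-s_0)$$
*with $\rho,\sigma\in\mathbb C[T]$. The following are equivalent:*

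(1) *All solutions are holomorphic at $s_0$, and their Wronskian has a simple zero there.*

(2) *The leading term of $\rho$ is $-T^{l-1}$, and $T\rho+\sigma=(\xi+\frac12)\rho$ for some $\xi\in\mathbb C$.*

*Proof.* By Liouville's formula, the Wronskian has a simple zero exactly when $\rho$ has leading term $-T^{l-1}$. Assume this. The singularity is regular, so formal power series solutions converge.

Let $f=\sum f_k(s-s_0)^k/k!$. The $j$-th derivative of $(s-s_0)\mathcal Df$ at $s_0$ is $(j-1)f_{l-1+j}$ plus a combination of earlier coefficients. For $j\ge2$, its vanishing determines $f_{l-1+j}$. For $j=0$ and $j=1$, we get the equations
$$\rho(\partial)f(s_0)=0,\qquad(\partial\rho(\partial)+\sigma(\partial))f(s_0)=0$$
on $f_0,\dots,f_l$. Hence there are $l$ independent holomorphic solutions if and only if the second equation is a multiple of the first. ∎

When these conditions hold, we say that $s_0$ is an *apparent singularity with parameter $\xi$*.

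For $u\in\mathcal U$ and $\xi\in\mathbb C^n$, let $Y=Y(u,\xi)$ be the $n\times n$ matrix with entries
$$Y_{ii}=\xi_i,\qquad Y_{ij}=-\frac{u_i}{u_i-u_j}\quad(i\neq j).$$

**Lemma 2.2.** *Let $P\in\mathbb C[T]$ be monic of degree $l$, let $\rho=(\rho_1,\dots,\rho_n)$ be a column of polynomials of degree $<l$, and put*
$$\mathcal D=P(\partial)+\sum_j\frac t{t-u_j}\,\rho_j(\partial).$$
*Then $\mathcal D$ has an apparent singularity with parameter $\xi_i$ at $t=u_i$, for every $i$, if and only if*
$$(T-Y)\rho=-P\,\mathbf 1.\tag{2.3}$$
*In this case the value $P_\infty(\partial)$ of $\mathcal D$ at $t=\infty$ satisfies*
$$P_\infty/P=1-\mathbf 1^{\mathsf T}(T-Y)^{-1}\mathbf 1.\tag{2.4}$$

*Proof.* If $u_i=e^{s_0}$, then $t/(t-u_i)=(s-s_0)^{-1}+\frac12+O(s-s_0)$. So, at this point,
$$\sigma=P+\tfrac12\rho_i+\sum_{j\ne i}\frac{u_i}{u_i-u_j}\rho_j.$$
The identity in Lemma 2.1(2) is then the $i$-th row of (2.3). That row also forces the leading term of $\rho_i$ to be $-T^{l-1}$. Finally, $P_\infty=P+\sum_j\rho_j$. ∎

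### 2.B. The differential operator of a lattice

Let $\mathcal Q_l$ be the analytic space of lattices $L\supset L_0$ such that $L/L_0$ has dimension $l$ and is supported in the disc $|z|<1/2$. To $g=(g_1,\dots,g_m)\in L$ we attach the exponential polynomial
$$\hat g(s)=\sum_{j=1}^m\oint_{|z|=1/2}g_j(z)\,e^{(j+z)s}\,dz.$$
A pole of $g_j$ at $h$ contributes a non-zero polynomial multiple of $e^{(j+h)s}$, and $j+h$ determines $(j,h)$. So $\hat g$ determines $g$ modulo $L_0$. The functions $\hat g$ thus form an $l$-dimensional space $F_L$, which determines $L$ and depends holomorphically on it.

Let $\operatorname{Wr}_L\neq0$ be the Wronskian of $F_L$, defined up to a scalar. Let $\mathcal D_L$ be the monic operator of order $l$ with kernel $F_L$.

Translating $s$ by $s_0$ corresponds to the operator $e^{s_0z}\operatorname{diag}(e^{s_0},\dots,e^{ms_0})$ on polar parts. Since $e^{s_0z}$ preserves $L/L_0$, we have
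$$F_L(\,\cdot+s_0)=F_{\operatorname{diag}(e^{s_0},\dots,e^{ms_0})L}.\tag{2.5}$$
In particular, $F_L$ is stable under translation by $2\pi\sqrt{-1}$. The $l\times l$ determinants of derivatives of a basis of $F_L$ are therefore exponential polynomials which this translation multiplies by one and the same scalar. Each of them is a fixed exponential times a Laurent polynomial in $t$. It follows that the coefficients of $\mathcal D_L$ are rational functions of $t$.

For $u\in\mathcal U$, let $\mathcal Q_l(u)$ be the set of $L$ such that $\operatorname{Wr}_L$ is an exponential times $\prod_i(t-u_i)$. For such an $L$, the only poles of $\mathcal D_L$ in $\mathbb C^\times$ are simple poles at the $u_i$, and these are apparent singularities. Their parameters define a map
$$\boldsymbol\xi:\mathcal Q_l(u)\longrightarrow\mathbb C^n,$$
which is holomorphic in the pair $(L,u)$.

**Proposition 2.6.** *Let $L\in\mathcal G\cap\mathcal Q_l(u)$. Then $u$ and $\boldsymbol\xi(L)$ determine $\mu(L)-\mu'(L)$. Together with $\mu(L)$, they determine $L$.*

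*Proof.* By (2.5), the translates of $F_L$ tend to $F_{z^{-\mu(L)}L_0}$ as $\operatorname{Re}s_0\to-\infty$. This limit is the kernel of $\prod_j(\partial-j)^{\mu_j(L)}$, and its Wronskian vanishes nowhere. So $\mathcal D_L$ tends to that operator as $t\to0$. In the same way, it tends to $\prod_j(\partial-j)^{\mu'_j(L)}$ as $t\to\infty$.

Hence $\mathcal D_L$ has the form considered in Lemma 2.2, with $P=\prod_j(T-j)^{\mu_j(L)}$. The first assertion follows from (2.4). If $\mu(L)$ is also known, then (2.3) determines $\rho$, and so $\mathcal D_L$, $F_L$ and $L$. ∎

## 3. Gaudin eigenspaces

> **Notation.** *Until §3.C, we fix integers $r_a\ge1$ and $d_a\ge0$ with $r_a+d_a\le m$, for $1\le a\le l$, and we set $n=\sum d_a$. For $h\in\mathbb C^l$ with $|h_a|<1/2$, we put $\theta_a=r_a+h_a$ and $M_h=S(\theta_1,d_1)\times\dots\times S(\theta_l,d_l)$.*

### 3.A. Zero-cycles

When the $h_a$ are distinct, let
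$$C_h=\mathbb P_{r_1,d_1}(h_1)\times\dots\times\mathbb P_{r_l,d_l}(h_l)\subset\mathcal Q_l.$$
The spaces $F_L$ for $L\in C_h$ are exactly the spaces $\langle t^{\theta_1}p_1,\dots,t^{\theta_l}p_l\rangle$, where $p_a\in\mathbb C[t]$ is non-zero of degree $\le d_a$. Their Wronskians lie in $t^{\sum\theta_a}\mathbb C[t]_{\le n}$.

Note that $\sum h_a$ is the trace of $z$ on $L/L_0$. So the condition
$$w(L):=t^{-\sum r_a-\operatorname{Tr}(z,L/L_0)}\operatorname{Wr}_L\in\mathbb C[t]_{\le n}$$
defines a closed subspace of $\mathcal Q_l$, which contains all the $C_h$ and their limits. On this subspace, $w$ is a holomorphic map to $\mathbb P^n=\mathbb P(\mathbb C[t]_{\le n})$.

Once the eigenvalues of $z$ on $L/L_0$ are fixed, $w$ is a linear projection in Plücker coordinates, without base point. It is therefore finite on any projective variety of such lattices.

Let $C$ be such a variety, of dimension $n$, and let $u\in\mathcal U$. Take the fiber of $w:C\to\mathbb P^n$ over $\prod_i(t-u_i)$, counted with local degrees, and let $\Sigma_u(C)$ be its image under $\boldsymbol\xi$. This is a zero-cycle on $\mathbb C^n$, and its degree is the Plücker degree of $C$. We extend $\Sigma_u$ to cycles by linearity.

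The map $\Sigma_u$ commutes with limits of cycles in one-parameter families. Indeed, $w$ makes the total space of such a family a finite branched cover of the product of $\mathbb P^n$ and a disc, so conservation of number applies [Fu, Chap. 10–11].

### 3.B. Distinct points

**Proposition 3.1.** *If the $h_a$ are distinct, then $\operatorname{Sp}_u(M_h)=\Sigma_u(C_h)$ for all $u\in\mathcal U$.*

*Proof.* Both sides are continuous in $h$, and holomorphic in $u$ as points of a symmetric power of $\mathbb C^n$. We may therefore assume that $1,h_1,\dots,h_l$ are linearly independent over $\mathbb Q$ and that all the ratios $u_j/u_{j+1}$ are very small.

By Theorem 1.2(c), the $G_i(u)$ then have $n!/\prod d_a!$ distinct joint eigenvalues on $M_h$. This number is also the degree of the Segre variety $C_h$. So it suffices to show that each joint eigenvalue $\xi$ is equal to $\boldsymbol\xi(L)$ for some $L\in C_h\cap\mathcal Q_l(u)$.

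As an $\mathfrak S_n$-module, $M_h$ is a permutation module, so it has a non-zero invariant linear form $\phi$. Since $M_h$ is simple, any joint eigenvector of the $X_i$ generates it over $\mathbb C\mathfrak S_n$, and so is not killed by $\phi$. By continuity, $\phi$ kills no joint eigenvector of the $G_i(u)$. Choose one, $y$, with eigenvalue $\xi$ and $\phi(y)=1$.

Put $a_i^{(k)}=\phi(\bar X_i^ky)$. Since $\bar X_i^k(i\,j)=(i\,j)\bar X_j^k$, we have
$$\xi_ia_i^{(k)}=\phi(\bar X_i^kG_i(u)y)=a_i^{(k+1)}+\sum_{j\ne i}\frac{u_i}{u_i-u_j}\,a_j^{(k)}.$$
In other words, $a^{(k)}=Y^k\mathbf 1$ with $Y=Y(u,\xi)$.

Let $P=\prod_a(T-\theta_a)$. By Theorem 1.2(c), $P(X_1)$ vanishes on $M_h$. Each $\bar X_i$ is conjugate to $X_1$, so $P(Y)\mathbf 1=0$. Hence
$$\rho=-(T-Y)^{-1}(P(T)-P(Y))\mathbf 1$$
is a column of polynomials satisfying (2.3). Let $\mathcal D$ be the corresponding operator of Lemma 2.2. Its solutions are entire functions of $s$.

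The points $t=0$ and $t=\infty$ are regular singular. The exponents at $0$ are the $\theta_a$, which are distinct modulo $\mathbb Z$. So $\operatorname{Ker}\mathcal D$ has a basis $(t^{\theta_a}p_a(t))$ in which each $p_a$ is entire and of polynomial growth. Thus $p_a$ is a polynomial. If $d'_a$ is its degree, then $P_\infty=\prod_a(T-\theta_a-d'_a)$.

Comparing the coefficients of $T^{-2}$ in (2.4), we get, modulo $\mathbb Z$,
$$\sum_ad'_a\theta_a\equiv\mathbf 1^{\mathsf T}Y\mathbf 1\equiv\sum_i\xi_i\equiv\sum_ad_a\theta_a.$$
The last congruence holds because $\sum G_i(u)=\sum X_i$. Our assumption on $h$ now gives $d'_a=d_a$ for all $a$. So $\operatorname{Ker}\mathcal D=F_L$ for some $L\in C_h$.

The polynomial $w(L)$ has degree $\le n$ and vanishes at $u_1,\dots,u_n$. Hence $L\in\mathcal Q_l(u)$, and $\boldsymbol\xi(L)=\xi$ by construction. ∎

**Corollary 3.2.** *For all $u\in\mathcal U$,*
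$$\operatorname{Sp}_u(M_0)=\sum_Z\,[[M_0]:b_Z]\;\Sigma_u(Z),$$
*where $Z$ runs over the MV cycles of origin $\sum_a\varepsilon_{r_a}$ such that $b_Z$ occurs in $[M_0]$.*

*Proof.* Write $\prod_{a\le k}x_{r_a,r_a+d_a}=\sum_Zc_Z^{(k)}b_Z$, where the cycles $Z$ have origin $\sum_{a\le k}\varepsilon_{r_a}$. Suppose that $h_1=\dots=h_k=0$ and that $h_{k+1},\dots,h_l$ are distinct and non-zero. We claim that
$$\operatorname{Sp}_u(M_h)=\sum_Zc_Z^{(k)}\,\Sigma_u\Bigl(Z(0)\times\prod_{a>k}\mathbb P_{r_a,d_a}(h_a)\Bigr).$$
For $k=1$, this is Proposition 3.1. To pass from $k$ to $k+1$, let $h_{k+1}$ tend to $0$. The left-hand side is continuous in $h$. On the right-hand side, the factors at $h_{k+2},\dots,h_l$ do not move, and the limit of the other two is given by Theorem 1.1(b). The case $k=l$ is the corollary. ∎

### 3.C. Proof of Theorem B

The center of $\mathbb H_n$ decomposes a module according to its multiset of contents. So we may assume that $[M]$ has a weight $\nu$, of height $n$.

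Choose $(r_1,\dots,r_l)$ so that it contains each $i$ exactly $\nu_i$ times, and set $\mu=\sum_a\varepsilon_{r_a}$. Since $d_a=0$ is allowed, every monomial of weight $\nu$ in the $x_{ij}$ has the form $\prod_ax_{r_a,r_a+d_a}$.

These monomials span the weight space. So every $b_Z$ of weight $\nu$ occurs in one of them, and $\Sigma_u(Z)$ is defined for all MV cycles $Z$ of origin $\mu$ and weight $\nu$. By Theorem 1.2(a), Corollary 3.2 and additivity,
$$\operatorname{Sp}_u(M)=\sum_Z\,[[M]:b_Z]\;\Sigma_u(Z).\tag{3.3}$$

Each map $w:Z\to\mathbb P^n$ is finite and surjective. For general $u$, its fiber over $\prod(t-u_i)$ is therefore non-empty and reduced. Moreover, this fiber consists of lattices $L$ which satisfy $\mu(L)=\mu$ and $\mu'(L)=\mu-\nu$, and which lie in no other MV cycle of origin $\mu$ and weight $\nu$.

By Proposition 2.6, each $\Sigma_u(Z)$ is then a reduced set $\Sigma_Z$. The same proposition shows that these sets are pairwise disjoint, also when $\nu$ varies. The first assertion of Theorem B now follows from (3.3). For the second one, take $M$ simple and use Theorem 1.2(b). ∎

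## 4. Cluster monomials

The initial seed of $\mathbb C[N]$ consists of the minors $\delta_{k,j}$ with rows $1,\dots,k$ and columns $j-k+1,\dots,j$, for $1\le k<j\le m$. The frozen variables are the $\delta_{k,m}$. They may occur in cluster monomials, and are not inverted.

We use two known facts. Every element of $\mathbb C[N]$ is a Laurent polynomial in the variables of each seed [BFZ, GLS]. Every cluster monomial belongs to the dual canonical basis [KKKO].

### 4.A. The initial seed

**Lemma 4.1.** *A cluster monomial which is proportional to $b_Z$ is equal to $b_Z$.*

*Proof.* Apply maximal divided powers of the $e_i$ to both elements until they become constant. By Theorem 1.1(c), both constants are $1$. ∎

**Lemma 4.2.** *Every monomial in the $\delta_{k,j}$ belongs to the MV basis.*

*Proof.* Say that an MV cycle has *size $j$* if all its lattices have the form $K\oplus\mathbb C[z]^{m-j}$. The cycle $Z''=Z_{\{j-k+1,\dots,j\}}$ has size $j$. It is the full Grassmannian of $k$-planes in $\mathbb C^j$, and $b_{Z''}=\delta_{k,j}$.

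Let $Z'$ be any MV cycle of size $j$, and view its points as lattices $K$ of rank $j$. Consider the triples $(h,K,\tilde K)$ such that
$$h\in\mathbb C,\qquad K\in Z',\qquad K\subset\tilde K\subset(z-h)^{-1}K,\qquad\dim\tilde K/K=k.$$
They form a Grassmannian bundle over $\mathbb C\times Z'$, so this family is proper over $\mathbb C$ and has irreducible fibers. For $h\ne0$, the map to $\tilde K$ sends the fiber onto $Z'(0)\times Z''(h)$.

The limit cycle is thus supported in the image of the fiber at $0$. This image is irreducible, of dimension at most $\dim Z'+\dim Z''$. By Theorem 1.1(b), $b_{Z'}\delta_{k,j}$ is a multiple of a single $b_Z$, and $Z$ has size $j$.

It remains to multiply the factors of the monomial in order of increasing $j$, and to apply Lemma 4.1. ∎

### 4.B. Proof of Theorem A

By Lemma 4.2, it suffices to show that if all the monomials of a seed belong to the MV basis, then so do those of an adjacent seed. Let $xx'=m_1+m_2$ be the exchange relation. Let $y=x'^km_0$, where $m_0$ is a monomial in the variables common to the two seeds.

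Since $y$ belongs to the dual canonical basis, Theorem B gives $y=\sum c_Zb_Z$ with all $c_Z\ge0$. Hence
$$\sum_Zc_Z\,x^kb_Z=\sum_{j=0}^k\binom kj\,m_0m_1^jm_2^{k-j}.$$
The monomials on the right belong to the MV basis, and so does $x^k$. The structure constants are non-negative, so there is no cancellation on the left.

Fix $Z$ with $c_Z>0$. Then $x^kb_Z$ is a combination of the monomials on the right. Setting $q=m_1/m_2$, we obtain
$$b_Z=y\,\frac{f(q)}{(1+q)^k}$$
for some polynomial $f$ of degree $\le k$.

Now $b_Z/y$ is a Laurent polynomial in the variables of the new seed, and $q$ is a Laurent monomial in these variables. So $f(q)/(1+q)^k$ has no pole along $q=-1$, and is therefore constant. By Lemma 4.1, $y=b_Z$. ∎

## 5. Cellular characters

### 5.A. Verma modules

Let $W\subset\mathbf{GL}(V)$ be a complex reflection group, and let $V_{\rm reg}$ be the complement of its reflecting hyperplanes. Let $a$ be a conjugation invariant function on the set of reflections; in [Bon] it is written $\det(s)c_k(s)$. For a reflection $s$, let $\alpha_s$ be an equation of its hyperplane.

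For $v\in V_{\rm reg}$, the Gaudin operators
$$D_y^v=\sum_sa(s)\frac{\langle y,\alpha_s\rangle}{\langle v,\alpha_s\rangle}\,s\qquad(y\in V)$$
commute. For $\chi\in\operatorname{Irr}(W)$ and $v^*\in V^*$, let $E_\chi^{v,v^*}$ be their joint generalized eigenspace in a module $E_\chi$ affording $\chi$. Let $\Gamma\subset V_{\rm reg}\times V^*$ be the locus where one of these spaces is non-zero.

For an irreducible component $\mathcal X$ of $\Gamma$ and a general point $(v,v^*)\in\mathcal X$, put
$$\gamma_{\mathcal X}=\sum_\chi\dim(E_\chi^{v,v^*})\,\chi.$$
This depends only on the $W$-orbit of $\mathcal X$. The $\gamma_{\mathcal X}$ are the *Calogero–Moser cellular characters* [BR]. All of them are obtained from a single general $v$ by varying $v^*$.

Let $\mathbf H=\mathbb C[V]\otimes\mathbb CW\otimes\mathbb C[V^*]$ be the associated rational Cherednik algebra at $t=0$, graded by $\deg V^*=1$ and $\deg V=-1$. Let $\mathbf Z$ be its center, and let $e$ be the averaging idempotent of $W$. The Verma module $\Delta(\chi)=\mathbb C[V]\otimes E_\chi$ is induced from $E_\chi$, on which $V$ acts by $0$. We need the following facts from [EG], [BR] and [Bon, §§3–4].

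- Multiplication by $e$ identifies $\mathbf Z$ with $e\mathbf He$.
- The minimal primes of $\mathbf Z$ over $\mathbb C[V^*]^W_+$ are homogeneous. They correspond bijectively to the $W$-orbits of components of $\Gamma$, and we write $\mathfrak z_{\mathcal X}$ for the prime attached to $\mathcal X$.
- The length of $e\Delta(\chi)$ at $\mathfrak z_{\mathcal X}$ is $\langle\chi,\gamma_{\mathcal X}\rangle$.

**Proposition 5.1.** *For each component $\mathcal X$, there is a virtual character $\psi_{\mathcal X}$ of $W$ such that $\langle\psi_{\mathcal X},\gamma_{\mathcal Y}\rangle$ is $1$ if $\mathcal Y$ is $W$-conjugate to $\mathcal X$, and $0$ otherwise.*

*Proof.* Consider the graded $\mathbf H$-modules $M$ which are finitely generated over $\mathbb C[V]$. The ideal $\mathbb C[V^*]^W_+$ acts nilpotently on them. So the length of $eM$ at each $\mathfrak z_{\mathcal Y}$ is finite, and it is additive in $M$.

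We first check, by an argument of the type used in [GGOR], that the shifted Verma modules generate the Grothendieck group of this category. If $M$ is free over $\mathbb C[V]$, then its part of lowest degree is killed by $V$. This part generates a direct sum of shifted Verma modules, with free quotient. By induction on the rank, $M$ has a Verma filtration.

Any $M$ is a quotient of a module which is free over $\mathbb C[V]$: induce a finite dimensional graded generating subspace stable under $\mathbb C[V^*]\rtimes W$. By Hilbert's syzygy theorem, $M$ has a finite resolution by such modules.

Now take $M=\mathbf He/\mathfrak z_{\mathcal X}\mathbf He$, so that $eM=\mathbf Z/\mathfrak z_{\mathcal X}$. Writing its class as an integral combination of shifted Verma modules gives $\psi_{\mathcal X}$. ∎

### 5.B. Action of the normalizer

> **Hypothesis.** *In this subsection, $W'$ is a normal reflection subgroup of $W$, of prime index $p$, which contains every reflection $s$ with $a(s)\neq0$. We fix $\tau\in W\setminus W'$ and a linear character $\omega$ of $W$ with kernel $W'$.*

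For a virtual character $\gamma$ of $W$, let $\bar\gamma$ be the family of residues $\langle\gamma,\chi\rangle\bmod p$, indexed by the $\chi\in\operatorname{Irr}(W)$ with $\chi\omega=\chi$.

**Theorem 5.2.** *The family $(\bar\gamma)$, where $\gamma$ runs over the cellular characters such that $\bar\gamma\ne0$, is linearly independent over $\mathbb F_p$.*

*Proof.* The groups $W$ and $W'$ have the same Gaudin operators, and so the same variety $\Gamma$ over $V_{\rm reg}$. We mark with a prime the objects attached to $W'$. Frobenius reciprocity gives $\gamma_{\mathcal X}=\operatorname{Ind}\gamma'_{\mathcal X}$. Since $\tau D_y^v\tau^{-1}=D^{\tau v}_{\tau y}$, the element $\tau$ permutes the generalized eigenspaces, and ${}^\tau\gamma'_{\mathcal X}=\gamma'_{\tau\mathcal X}$.

Suppose that $\tau$ fixes the $W'$-orbit of $\mathcal X$, so that $\gamma'_{\mathcal X}$ is $\tau$-stable. If $\chi\omega=\chi$, then the restriction of $\chi$ to $W'$ is a sum of $p$ characters conjugate under $\tau$. So $p$ divides $\langle\gamma_{\mathcal X},\chi\rangle$, and $\bar\gamma_{\mathcal X}=0$.

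Therefore, if $\bar\gamma_{\mathcal X}\ne0$, the $W'$-orbits of $\mathcal X,\tau\mathcal X,\dots,\tau^{p-1}\mathcal X$ are distinct. Put $\psi=\operatorname{Ind}\psi'_{\mathcal X}$. Then
$$\langle\psi,\gamma_{\mathcal Y}\rangle=\sum_{j=0}^{p-1}\langle\psi'_{\mathcal X},\gamma'_{\tau^j\mathcal Y}\rangle$$
is $1$ if $\mathcal Y$ is $W$-conjugate to $\mathcal X$, and $0$ otherwise.

Both $\psi$ and $\gamma_{\mathcal Y}$ are invariant under multiplication by $\omega$. So the characters $\chi$ with $\chi\omega\ne\chi$ contribute a multiple of $p$ to this scalar product. Thus $\bar\psi$ pairs to $1$ with $\bar\gamma_{\mathcal X}$, and to $0$ with all the other $\bar\gamma$. ∎

### 5.C. The groups $G(l,1,n)$

Let $W=G(l,1,n)$, and let $\zeta$ be a primitive $l$-th root of unity. Let $t_i\in W$ multiply the $i$-th coordinate by $\zeta$. To $r=(r_0,\dots,r_{l-1})\in\mathbb Z^l$, with mean value $\bar r$, we attach the parameter defined by
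$$a((i\,j))=\frac1l,\qquad\sum_{k=1}^{l-1}a(t_i^k)\,\zeta^{kc}=r_c-\bar r\quad(0\le c<l).$$
Up to a scalar and to the labelling of the components, this is the parameter of [La].

For an $l$-partition $\lambda=(\lambda^0,\dots,\lambda^{l-1})$ of $n$, the module $E_\lambda$ affording $\chi_\lambda$ is induced from the tensor product of the Specht modules of the $\lambda^c$. The $t_i$ act by $\zeta^c$ on the $c$-th factor.

Adding the same integer to all the $r_c$ does not change $a$. So we may choose $m$ and $r$ with $n\le r_c\le m-n$. Let $\Delta_\lambda$ be the product over $c$ of the minors with rows $1,\dots,r_c$ and columns $\{r_c+1-k+\lambda^c_k\}_{1\le k\le r_c}$.

Leclerc and Miyachi [LM] expand the canonical basis of the Cartan component of $\bigotimes_c\Lambda^{r_c}\mathbb C^m$ on the standard basis, at $q=1$. The $\Delta_\lambda$ are the matrix coefficients of this standard basis. By duality, their *constructible characters* are the non-zero sums
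$$\gamma_b=\sum_\lambda[\Delta_\lambda:b]\,\chi_\lambda,$$
where $b$ runs over the dual canonical basis. Their expansion is unitriangular, which has two consequences. The non-zero $\gamma_b$ are linearly independent, and every $b$ with $\gamma_b\ne0$ is an integral combination of the $\Delta_\lambda$.

**Lemma 5.3.** *The action of $\mathfrak S_n$ on $E_\lambda$ extends to an action of $\mathbb H_n$, with class $\Delta_\lambda$. If $u_i=v_i^l$ and $(y_i)$ is the standard basis of $V$, then the operators $v_iD^v_{y_i}+\bar r$ are simultaneously conjugate to the $G_i(u)$.*

*Proof.* Write $t_i=\zeta^{c_i}$ on $E_\lambda$, where the operator $c_i$ is diagonalizable with eigenvalues in $\{0,\dots,l-1\}$. Let $\pi_{ij}$ be the spectral projector on which $c_i<c_j$.

The reflection with hyperplane $v_i=\zeta^kv_j$ is $(i\,j)t_j^kt_i^{-k}$. Summing a geometric series gives
$$\frac1l\sum_{k=0}^{l-1}\frac{v_i}{v_i-\zeta^kv_j}\,t_j^kt_i^{-k}=\Bigl(\frac{v_j}{v_i}\Bigr)^{c_i-c_j}\Bigl(\frac{u_i}{u_i-u_j}-\pi_{ij}\Bigr).$$
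With $g=\prod_iv_i^{c_i}$, we obtain
$$g^{-1}(v_iD^v_{y_i}+\bar r)g=\bar X_i+\sum_{j\ne i}\frac{u_i}{u_i-u_j}(i\,j),\qquad\text{where}\quad\bar X_i=r_{c_i}-\sum_{j\ne i}(i\,j)\pi_{ij}.$$
The group $\mathfrak S_n$ permutes these operators $\bar X_i$. The operators $X_i=\bar X_i+\sum_{j<i}(i\,j)$ commute, because they are limits of commuting operators. So we have an action of $\mathbb H_n$.

On the subspace where $c_1\ge\dots\ge c_n$, we have
$$X_i=r_{c_i}+\sum_{j<i,\ c_j=c_i}(i\,j).$$
This subspace is the tensor product of the Specht modules, with the $X_i$ acting as Jucys–Murphy elements shifted by the $r_c$. It generates $E_\lambda$ under $\mathfrak S_n$. By comparing dimensions, $E_\lambda$ is parabolically induced from it.

The joint eigenvalues on the $c$-th factor are the content sequences of the standard tableaux of shape $\lambda^c$, shifted by $r_c$. By Theorem 1.2(a), the class of this factor is the $c$-th minor in $\Delta_\lambda$. ∎

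Theorem C(a) follows at once from Lemma 5.3 and Theorem B.

### 5.D. Proof of Theorem C(b)

The function $\Delta_\lambda$ is unchanged if we permute the pairs $(r_c,\lambda^c)$, or if we delete a pair with $\lambda^c=\varnothing$. By Theorem C(a), if the cellular and constructible characters agree for $r$, then they agree for every rearranged subsequence of $r$.

We may therefore take $W=G(4,1,16)$ and $r=(4,2,4,2)$. We omit from the notation the common shift of all charges and contents made in §5.C.

For a multisegment $\mathbf m=\sum[i,j]$, put $x^{\mathbf m}=\prod x_{i,j+1}$. The dual canonical basis element $b(\mathbf m)$ is $x^{\mathbf m}$ plus an integral combination of monomials which are lower in Zelevinsky's order. Leclerc [Le] proved that
$$b(\mathbf m)^2=b(2\mathbf m)+b(\mathbf m')\tag{5.4}$$
for
$$\mathbf m=[1,2]+[2,4]+[3,3]+[4,5],$$
$$\mathbf m'=[1,2]+[2,3]+[3,4]+[4,5]+[1,4]+[2,5].$$

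For our parameter, $a(t_i)=a(t_i^3)=0$. So Theorem 5.2 applies with $W'=G(4,2,16)$, $p=2$ and $\tau=t_1$. The characters fixed by $\omega$ are the $\chi_{(\beta,\beta)}$, where $\beta$ is a bipartition of $8$. We have $\Delta_{(\beta,\beta)}=\Delta_\beta^2$, where $\Delta_\beta$ is taken with the charges $(4,2)$. Let $\mathcal S\subset\mathbb F_2[x_{ij}]$ be the span of the $\Delta_\beta^2$.

Assume that the cellular and constructible characters agree. By Theorem 5.2, the non-zero columns of the matrix $([\Delta_\beta^2:b]\bmod2)_{\beta,b}$ are then linearly independent. Its row space is therefore a coordinate subspace. In other words, $\mathcal S$ is spanned by a subset of the dual canonical basis.

For $\beta=((2,1),(3,2))$, the contents of the rows form the multisegment $\mathbf m$. So $\Delta_\beta$ is $x^{\mathbf m}$ plus lower terms, and $[\Delta_\beta:b(\mathbf m)]=1$. As recalled in §5.C, this implies that $b(\mathbf m)$ is an integral combination of the $\Delta_\beta$. Squaring modulo $2$, we get $b(\mathbf m)^2\in\mathcal S$.

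By (5.4), it follows that $b(\mathbf m')\in\mathcal S$. But every monomial occurring in an element of $\mathcal S$ is a square, whereas $b(\mathbf m')$ contains the square-free monomial $x^{\mathbf m'}$ with coefficient $1$. This is a contradiction. ∎

## 6. Complements

### 6.A. Remaining cases

Our proofs of Theorems A and B concern type $A$ only. In other simply-laced types, the argument of §4.B reduces the conjecture on cluster monomials to the analogues of Lemma 4.2 and of the positivity in Theorem B.

Theorem C(b) does not decide Lacabanne's conjecture for $l=3$. By Theorem C(a), that case is now a question about the MV basis and the dual canonical basis in highest weight modules of level three.

### 6.B. Two points

**Example 6.1.** For $n=2$, a direct computation in $\mathbb H_2$ gives
$$(G_1(u)-G_2(u))^2=(X_1-X_2)^2+\frac{4u_1u_2}{(u_1-u_2)^2}.$$

On $S(1,1)\times S(2,1)$, the eigenvalues of $G_1-G_2$ are $\pm(u_1+u_2)/(u_1-u_2)$. They are rational in $u$. They belong to two different MV cycles, which correspond to the two terms of
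$$x_{12}x_{23}=x_{13}+(x_{12}x_{23}-x_{13}).$$

On $S(1,1)\times S(1,1)$, the eigenvalues are $\pm2\sqrt{u_1u_2}/(u_1-u_2)$. They are conjugate over $\mathbb C(u_1,u_2)$ and come from a single MV cycle, with basis element $x_{12}^2$. After the substitution $u_i=v_i^2$, they become rational and are exchanged by $v_1\mapsto-v_1$. This is an example of the free $\tau$-orbits in Theorem 5.2, for $G(2,2,2)\subset G(2,1,2)$. ∎

## References

[AK] J. Anderson, M. Kogan, *The algebra of Mirković–Vilonen cycles in type A*, Pure Appl. Math. Q. 2 (2006).

[Ar] S. Ariki, *On the decomposition numbers of the Hecke algebra of $G(m,1,n)$*, J. Math. Kyoto Univ. 36 (1996).

[BDK] R. Bai, A. Dranowski, J. Kamnitzer, *Computing fusion products of MV cycles using the Mirković–Vybornov isomorphism*, preprint (2021).

[BGL] P. Baumann, S. Gaussent, P. Littelmann, *Bases of tensor products and geometric Satake correspondence*, J. Eur. Math. Soc. 26 (2024).

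[BKK] P. Baumann, J. Kamnitzer, A. Knutson, *The Mirković–Vilonen basis and Duistermaat–Heckman measures*, with an appendix by A. Dranowski, J. Kamnitzer and C. Morton-Ferguson, Acta Math. 227 (2021).

[BFZ] A. Berenstein, S. Fomin, A. Zelevinsky, *Cluster algebras III*, Duke Math. J. 126 (2005).

[Bon] C. Bonnafé, *Regular automorphisms and Calogero-Moser families*, preprint (2021).

[BR] C. Bonnafé, R. Rouquier, *Cherednik algebras and Calogero-Moser cells*, arXiv:1708.09764.

[BK] J. Brundan, A. Kleshchev, *The degenerate analogue of Ariki's categorification theorem*, Math. Z. 266 (2010).

[Ch] I. Cherednik, *A unification of Knizhnik–Zamolodchikov and Dunkl operators via affine Hecke algebras*, Invent. Math. 106 (1991).

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002).

[Fu] W. Fulton, *Intersection theory*, second edition, Springer, 1998.

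[GLS] C. Geiss, B. Leclerc, J. Schröer, *Kac–Moody groups and cluster algebras*, Adv. Math. 228 (2011).

[GGOR] V. Ginzburg, N. Guay, E. Opdam, R. Rouquier, *On the category $\mathcal O$ for rational Cherednik algebras*, Invent. Math. 154 (2003).

[JL1] N. Jacon, A. Lacabanne, *On Calogero-Moser cellular characters for imprimitive complex reflection groups*, arXiv:2204.01014.

[JL2] N. Jacon, A. Lacabanne, *On the computation of the canonical basis for irreducible highest weight $U_q(\mathfrak{gl}_\infty)$-modules*, arXiv:2601.16889.

[Kam] J. Kamnitzer, *Perfect bases in representation theory: three mountains and their springs*, Proceedings of the ICM 2022.

[KKKO] S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, *Monoidal categorification of cluster algebras*, J. Amer. Math. Soc. 31 (2018).

[La] A. Lacabanne, *On a conjecture about cellular characters for the complex reflection group $G(d,1,n)$*, Ann. Math. Blaise Pascal 27 (2020).

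[Le] B. Leclerc, *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups 8 (2003).

[LM] B. Leclerc, H. Miyachi, *Constructible characters and canonical bases*, J. Algebra 277 (2004).

[LNT] B. Leclerc, M. Nazarov, J.-Y. Thibon, *Induced representations of affine Hecke algebras and canonical bases of quantum groups*, in Studies in memory of Issai Schur, Birkhäuser, 2003.

[LL] A. Leroux-Lapierre, *Category $\mathcal O$ and asymptotic characters*, preprint (2025).

[Ma] A. Matsuo, *Integrable connections related to zonal spherical functions*, Invent. Math. 110 (1992).

[MTV] E. Mukhin, V. Tarasov, A. Varchenko, *Schubert calculus and representations of the general linear group*, J. Amer. Math. Soc. 22 (2009).

[Qin] F. Qin, *Triangular bases in quantum cluster algebras and monoidal categorification conjectures*, Duke Math. J. 166 (2017).

[Wi] G. Wilson, *Collisions of Calogero–Moser particles and an adelic Grassmannian*, Invent. Math. 133 (1998).

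[Ze] A. Zelevinsky, *Induced representations of reductive $p$-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
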